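\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Rey}{\mathfrak R}
\newcommand{\D}{\mathcal D_\varepsilon}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Shallow-Water Limit with a Moving Shoreline]{Shallow-Water Limit with a Moving Shoreline for Finite-Energy Solutions of the Free-Surface Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Saint-Venant equations are the standard model of run-up and flooding, but the known justifications of this model require the depth to stay away from zero. We justify it in the presence of a moving shoreline, in one and two horizontal dimensions and over an arbitrary smooth bottom. For well-prepared data, every finite-energy solution of the free-surface Euler equations stays within $O(\e^2)$ of the Saint-Venant solution for as long as the latter is regular, where $\e$ is the aspect ratio. We show that this rate is optimal. No regularity of the free surface or of the contact line is assumed, and solutions in our class exist globally for all data. We also prove weak-strong uniqueness for water waves without surface tension, together with the convergence of air-water flows to water waves as the air density and the viscosity vanish. The proofs extend an effective relative entropy, used by Carrillo, Charles, Chen, and Yuan for steady gaseous stars, to moving incompressible fluids.
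\end{abstract}
\maketitle

\section{Introduction}

An ideal incompressible fluid lying above a solid bottom $\{z=\beta(x)\}$ is governed by the free-surface Euler equations:
\begin{equation}\label{euler}
\begin{cases}
\partial_t v+v\cdot\nabla v+\nabla p=-g\boldsymbol e,\quad \dv v=0 &\text{in }\mathcal O(t),\\
p=0&\text{on the free surface},\\
v\cdot n=0&\text{on the bottom}.
\end{cases}
\end{equation}
Here $x\in\T^d$ is the horizontal variable, $d\in\{1,2\}$, $\boldsymbol e$ is the upward unit vector, and $g>0$ is the gravity. The fluid domain $\mathcal O(t)$ is contained in
\[
\Omega:=\{(x,z)\in\T^d\times\R\,:\,z>\beta(x)\}
\]
and moves with the velocity $v$. Let $\e$ be the ratio of the depth to the horizontal scale. If lengths are measured in the horizontal scale and velocities in the speed of long waves, then
\begin{equation}\label{scaling}
\beta=\e b,\qquad g=\e^{-1},
\end{equation}
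for a fixed smooth profile $b$. As $\e\to0$, one formally finds a layer of depth $\e h(t,x)$ and horizontal velocity $U(t,x)$, where $(h,U)$ solves the Saint-Venant (or nonlinear shallow-water) equations:
\begin{equation}\label{sv}
\begin{cases}
\partial_t h+\dv(hU)=0,\\
\partial_tU+U\cdot\nabla U+\nabla(h+b)=0
\end{cases}
\qquad\text{in }\{h>0\}.
\end{equation}
The boundary of the wet region $\{h>0\}$ is the \emph{shoreline}. Predicting its motion is a main use of \eqref{sv} in coastal engineering and tsunami modeling; see \cite{CG,Th,La2}.

The passage from \eqref{euler} to \eqref{sv} was first justified for analytic data by Ovsjannikov \cite{Ov} and Kano--Nishida \cite{KN}. For Sobolev data and variable bottoms, it is due to Alvarez-Samaniego--Lannes \cite{AL} and Iguchi \cite{Ig}, with an error of order $\e^2$; see also \cite{La}. Castro--Lannes \cite{CL} included vorticity, and Bresch--Noble \cite{BN} treated viscous films. All these works concern smooth solutions whose depth is bounded below by a positive constant.

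With a shoreline, the two systems have been studied separately. System \eqref{sv} becomes a gas dynamics problem with vacuum. It was solved locally in time by Lannes--M\'etivier \cite{LM} for $d=1$, and it is covered by the physical vacuum theory \cite{CS,JM} when the bottom is flat. For \eqref{euler}, de Poyferr\'e \cite{dP} proved a priori estimates for small contact angles, and Ming--Wang \cite{MW} proved local well-posedness for $d=1$ with surface tension. These works keep $\e$ fixed. To our knowledge, the justification of \eqref{sv} with a shoreline has remained open in every class of solutions of \eqref{euler}.

The usual strategy is to bound smooth solutions of \eqref{euler} uniformly in $\e$. At a shoreline, this requires elliptic estimates in a moving corner whose opening tends to zero, and a proof that the thin tip of the fluid does not break up. Smooth water waves can in fact develop splash singularities \cite{CCFGG}. One would therefore prefer a method that asks for no regularity of the solution of \eqref{euler}. The difficulty is then that a layer of thickness $h^\e$ which has run onto dry land contributes only $(h^\e)^2/2$ to the standard relative potential energy. This does not control errors that are linear in its mass.

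Our starting point is the work of Carrillo--Charles--Chen--Yuan \cite{CCCY} on steady states $\bar\varrho$ of the compressible Euler-Riesz equations; see also \cite{CY}. For an internal energy $\mathsf e$, they use the effective relative entropy
\[
\mathsf e(\varrho)-\mathsf e(\bar\varrho)+G_\mu(\varrho-\bar\varrho),
\]
where $G_\mu$ comes from the Euler-Lagrange condition. It equals $-\mathsf e'(\bar\varrho)$ inside the star and is nonnegative outside, so the term $G_\mu\varrho$ penalizes the mass that has entered the vacuum. The same weight appears in Rein's variational distance \cite{Re}.

For a moving incompressible fluid there is no Euler-Lagrange condition, and we construct the weight instead. We continue the depth $h$ to a \emph{signed depth} $H$, which is negative on dry land. We then lift $H$ to a function $\phi$ on $\Omega$, which is minus an approximate pressure in the water and is positive elsewhere. If $\chi$ is the volume fraction of water and $\bar\chi$ is the indicator of $\{\phi<0\}$, the potential part of our relative energy is
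\[
\int_\Omega|\chi-\bar\chi|\,|\phi|.
\]
To leading order, its minimum over a vertical column of given mass is exactly the effective relative entropy of \cite{CCCY}, with $\mathsf e(\varrho)=\varrho^2/2$ and $G_\mu=-H$; see Lemma \ref{coer}. The continued fields do not solve the equations on dry land, but their errors are absorbed by this functional. Adding the non-hydrostatic pressure to $\phi$ then gives the optimal rate.

We use several other known ideas. The relative energy method goes back to Dafermos \cite{Da}, and Brenier \cite{Br} applied it to the hydrostatic limit between rigid walls. Our solutions carry a Reynolds stress, as in \cite{BDS,BFH}. Weighted volume errors were used by Fischer--Hensel \cite{FH} for two-phase flows with surface tension. Ifrim--Pineau--Tataru--Taylor \cite{IPTT} proved uniqueness among Lipschitz solutions of the free-boundary Euler equations by a closely related distance, also built from the pressure.

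Our main result is the shallow-water limit with a moving shoreline (Theorem \ref{main} and Corollary \ref{cor}). It holds on the whole interval of regularity of the Saint-Venant solution, with or without a non-degeneracy condition at the shoreline. The rate $\e^2$ is the one known for positive depth, and it cannot be improved (Theorem \ref{sharp}). The result applies to classical solutions of \eqref{euler} whenever they exist, and to a wider class of solutions which always exist (Theorem \ref{exist}).

We also show that these solutions coincide with a classical water wave while one exists (Theorem \ref{ws}). The same estimate gives the joint limit of vanishing air density and viscosity with no surface tension. For smooth solutions, the first limit was known with surface tension \cite{CCS,Pu}, and the second for one fluid \cite{MR}.

Our estimates are in energy norms. We do not construct smooth water waves with a contact line, and we do not treat bores or the no-slip condition.

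The paper is organized as follows. Section \ref{s2} contains the definitions and the main theorems. In Section \ref{s3}, we derive the relative energy estimates. Section \ref{s4} treats the shallow-water limit and its optimality. Weak-strong uniqueness is proved in Section \ref{s5}, and global existence in Section \ref{s6}.

\section{Preliminaries and Main Theorems}\label{s2}

Throughout, $\T^d$ is a flat torus of arbitrary period, and the bottom is smooth and nonnegative. We write $a_\pm=\max\{\pm a,0\}$. Integrals with no indicated domain are taken over $\Omega$.

\subsection{Finite-Energy Solutions}

A \emph{test field} is a compactly supported $V\in C^2([0,T]\times\overline\Omega;\R^{d+1})$ that is divergence free and tangent to $\partial\Omega$. A \emph{test function} is a $\psi\in C^1([0,T]\times\overline\Omega)$ that is bounded together with its first derivatives.

We allow for air of density $\delta\ge0$, the water then having density $1+\delta$, and for a viscosity of size $\nu\ge0$. System \eqref{euler} is the case $\delta=\nu=0$. The initial data are a measurable $\chi_0:\Omega\to[0,1]$ and a velocity $v_0$ such that
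\[
E_0:=\int\Big(\frac12(\chi_0+\delta)|v_0|^2+gz\chi_0\Big)<\infty.
\]

\begin{definition}\label{def}
A \emph{finite-energy solution} on $[0,T]$ consists of measurable functions $\chi\in[0,1]$ and $v$, a matrix field $S\in L^2((0,T)\times\Omega)$, and a weak-$*$ measurable family $\Rey(t)$ of positive semidefinite matrix-valued measures on $\overline\Omega$, with the following properties. We set $\rho:=\chi+\delta$, and values at time $0$ are those of the data.
\begin{enumerate}
\item[(a)] For a.e. $t$,
\[
E(t):=\int\Big(\frac12\rho|v|^2+gz\chi\Big)(t)+\frac12\tr\Rey(t)(\overline\Omega)\le E_0-\int_0^t\!\!\int|S|^2 .
\]
\item[(b)] For every test function $\psi$ and a.e. $t$,
\[
\int\chi\psi\,\Big|_0^t=\int_0^t\!\!\int\chi(\partial_t\psi+v\cdot\nabla\psi).
\]
If $\delta>0$, then also $\int v\cdot\nabla\psi=0$ for compactly supported $\psi$.
\item[(c)] For every test field $V$ and a.e. $t$,
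\begin{align*}
\int\rho v\cdot V\,\Big|_0^t
={}&\int_0^t\!\!\int\big(\rho v\cdot\partial_tV+\rho v\otimes v:\nabla V-g\chi V\cdot\boldsymbol e-\sqrt\nu\,S:\nabla V\big)\\
&+\int_0^t\!\!\int_{\overline\Omega}\nabla V:\dd\Rey .
\end{align*}
\end{enumerate}
We put $\Rey(0):=0$. By (b), the mass $M:=\int\chi$ is conserved.
\end{definition}

\begin{remark}
A classical solution of \eqref{euler}, with or without a contact line, is a finite-energy solution with $\chi=\mathbf 1_{\mathcal O(t)}$ and $\Rey=S=0$. Indeed, $\int_{\mathcal O(t)}\nabla p\cdot V=0$ for every test field.

Weak solutions of the two-phase Navier-Stokes equations of the type studied in \cite{Li}, with free slip on the bottom and with the energy inequality, are also included. For these, $\Rey=0$ and $\sqrt\nu\,S=\mu(\chi)(\nabla v+\nabla v^\top)$, where the viscosity $\mu(\chi)$ is at most $\nu/2$.
\end{remark}

\begin{theorem}[Global Existence]\label{exist}
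Let $\delta=\nu=0$. For all initial data with $E_0<\infty$, there exists $(\chi,v,\Rey)$ which, with $S=0$, is a finite-energy solution on $[0,T]$ for every $T>0$.
\end{theorem}

\subsection{Solutions of the Saint-Venant Equations with a Shoreline}

\begin{definition}\label{reg}
A pair $(h,U)$ is a \emph{regular solution} of \eqref{sv} on $[0,T]$, with wet region $\omega(t)$, if the following hold:
\begin{enumerate}
\item[(a)] $U\in C^3([0,T]\times\T^d)$, and $\omega(t)$ is the image under the flow of $U$ of a nonempty open set $\omega(0)$ with $C^2$ (possibly empty) boundary.
\item[(b)] $h>0$ in $\omega(t)$ and $h=0$ outside $\omega(t)$. On $\overline{\omega(t)}$, $h$ coincides with a function $\tilde h\in C^3([0,T]\times\T^d)$.
\item[(c)] The equations \eqref{sv} hold in $\omega(t)$.
\end{enumerate}
The shoreline is \emph{non-degenerate} if $\nabla\tilde h\ne0$ on $\partial\omega(t)$ for all $t\in[0,T]$.
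\end{definition}

Thus $(h,U)$ is only required to be $C^3$ up to the shoreline, and the values of $U$ on dry land are an arbitrary extension. We write
\[
D_U:=\partial_t+U\cdot\nabla_x,\qquad \ell(t,x):=\dist(x,\omega(t)).
\]

\begin{lemma}[Signed Depth]\label{signed}
For every regular solution, there exists $H\in C^1([0,T]\times\T^d)$ such that $H_+=h$, $H_-\ge\ell^2$, and the residuals
\[
R_1:=\partial_tH+\dv(HU),\qquad R_2:=D_UU+\nabla(H+b)
\]
satisfy
\begin{equation}\label{res}
|R_1|+|R_2|^2\le CH_-\qquad\text{on }[0,T]\times\T^d.
\end{equation}
If the shoreline is non-degenerate, then also $H_-\ge c\,\ell$ for some $c>0$.
\end{lemma}

\subsection{The Shallow-Water Limit}

Assume \eqref{scaling}, and fix a regular solution and its signed depth $H$. Let $s:=z-\e b(x)$ be the height above the bottom. Fix a smooth function $\theta$ with $\theta(s)=s$ for $s\le1$ and $\theta(s)=0$ for $s\ge2$. Define
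\begin{equation}\label{Veps}
V^\e:=\big(\theta'(s)U,\ \e\theta'(s)U\cdot\nabla b-\theta(s)\dv U\big),\qquad
\sigma:=\frac s\e-H,\qquad \bar\chi:=\mathbf 1_{\{\sigma<0\}}.
\end{equation}
Then $\bar\chi$ is the indicator of the layer $\{0<s<\e h\}$ predicted by \eqref{sv}. In this layer, $V^\e$ is the usual columnar velocity. We measure the error by
\begin{equation}\label{Deps}
\D(t):=\frac1\e\int\Big(\frac12\rho|v-V^\e|^2+|\chi-\bar\chi|\,|\sigma|\Big)(t)+\frac1{2\e}\tr\Rey(t)(\overline\Omega).
\end{equation}
The factor $\e^{-1}$ normalizes the volume of the layer.

\begin{theorem}[Shallow-Water Limit with a Moving Shoreline]\label{main}
Let $(h,U)$ be a regular solution of \eqref{sv} on $[0,T]$. There exist $\e_0,C>0$, depending only on $b$, $T$, and this solution, such that the following holds. For all $\e\in(0,\e_0]$ and $\delta,\nu\ge0$, every finite-energy solution in the scaling \eqref{scaling} satisfies
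\begin{equation}\label{mainest}
\D(t)\le C\Big(\D(0)+\e^4+\frac{\delta+\nu}\e\Big)\qquad\text{for a.e. }t\in[0,T].
\end{equation}
\end{theorem}

Let $v_{\rm h}$ be the horizontal part of $v$. The rescaled depth and discharge of the solution are
\[
h^\e:=\frac1\e\int_{\e b}^\infty\chi\dd z,\qquad m^\e:=\frac1\e\int_{\e b}^\infty\chi v_{\rm h}\dd z.
\]

\begin{corollary}\label{cor}
Let $\delta=\nu=0$, and suppose that
\begin{equation}\label{prepared}
\chi_0=\bar\chi(0),\qquad \frac1\e\int\chi_0|v_0-V^\e(0)|^2\le C_0\e^4 .
\end{equation}
Then, for $\e\le\e_0$ and a.e. $t\in[0,T]$,
\begin{gather*}
\|h^\e-h\|_{L^2(\T^d)}+\|m^\e-hU\|_{L^1(\T^d)}+\frac1\e\|\chi-\bar\chi\|_{L^1(\Omega)}\le C\e^2,\\
\int_{\T^d}\ell^2h^\e\dd x\le C\e^4,
\end{gather*}
where $C$ depends also on $C_0$. If the shoreline is non-degenerate, then $\ell^2$ can be replaced by $\ell$.
\end{corollary}

The last estimate controls the run-up. For a non-degenerate shoreline, the fraction of the water that lies farther than $r$ from the predicted wet region is at most $C\e^4/r$.

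\begin{remark}
The choice $v_0=V^\e(0)$ satisfies \eqref{prepared}. Irrotational data are also allowed. Suppose that $U(0)=\nabla\varphi$ in $\omega(0)$, and put
\[
\Phi:=\varphi+\e s\,U(0)\cdot\nabla b-\tfrac12s^2\dv U(0).
\]
Then $\nabla\Phi=V^\e(0)+O(\e^2)$ in the initial layer. Hence the $L^2$-projection of $V^\e(0)$ onto gradients in that layer satisfies \eqref{prepared}. This projection is divergence free and tangent to the bottom in the weak sense, because $V^\e(0)$ is.
\end{remark}

To state the optimality of the rate, set
\begin{equation}\label{a01}
a_0:=D_U(U\cdot\nabla b),\qquad a_1:=(\dv U)^2-D_U\dv U.
\end{equation}
In the wet region, define
\[
\mathcal N:=\nabla\Big(\frac{h^2}2a_0+\frac{h^3}3a_1\Big)+\Big(ha_0+\frac{h^2}2a_1\Big)\nabla b .
\]
This is the non-hydrostatic force of the Green-Naghdi model; see \cite{La2}.

\begin{theorem}[Optimality of the Rate]\label{sharp}
Let $\delta=\nu=0$ and $\mathcal N\not\equiv0$. There exists $c>0$ such that, for $\e\le\e_0$, every finite-energy solution in the scaling \eqref{scaling} satisfies
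\[
\operatorname*{ess\,sup}_{0<t<T}\D(t)\ge c\,\e^4.
\]
\end{theorem}

\begin{remark}
Thacker's oscillations \cite{Th} give an example. Let $b=\frac12|x|^2$ on a large ball, and let $X(t)\not\equiv0$ solve $\ddot X=-X$. Then
\[
h=\big(1-\tfrac12|x-X(t)|^2\big)_+,\qquad U=\dot X(t)
\]
is a regular solution for every $T$, with a non-degenerate moving shoreline. Here $a_1=0$, $a_0=|\dot X|^2-X\cdot x$, and $\mathcal N=h(a_0-\frac h2)X\not\equiv0$.
\end{remark}

\subsection{Weak-Strong Uniqueness for Water Waves}

We now fix $\beta$ and $g$. Let $(\bar\eta,\bar v,\bar p)$ be a solution of \eqref{euler} on $[0,T]$ in the domain $\{\beta<z<\bar\eta(t,x)\}$, where $\bar\eta>\beta$. We assume that it is $C^3$ up to the boundary and that
\begin{equation}\label{taylor}
\bar p\ge c_0(\bar\eta-z)\qquad\text{in the fluid, for some }c_0>0.
\end{equation}
This is the Taylor sign condition together with the positivity of the pressure. For irrotational flows over a flat bottom it holds automatically, by the maximum principle and Hopf's lemma as in \cite{Wu}, since $-\Delta\bar p=|\nabla\bar v|^2$ and $\partial_z\bar p=-g$ on the bottom.

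\begin{theorem}[Weak-Strong Uniqueness and Stability]\label{ws}
Assume \eqref{taylor}, and let $\bar\chi:=\mathbf 1_{\{z<\bar\eta\}}$. There exist a test field $V$ extending $\bar v$ and a constant $C$ such that, for all $\delta,\nu\ge0$ and every finite-energy solution, the quantity
\[
\mathcal D(t):=\int\Big(\frac12\rho|v-V|^2+|\chi-\bar\chi|\,|z-\bar\eta|\Big)(t)+\frac12\tr\Rey(t)(\overline\Omega)
\]
satisfies
\[
\mathcal D(t)\le C\big(\mathcal D(0)+\delta+\nu\big)\qquad\text{for a.e. }t\in[0,T].
\]
In particular, if $\delta=\nu=0$ and the initial data agree, then $\chi=\bar\chi$, $\chi v=\bar\chi\bar v$, and $\Rey=0$.
\end{theorem}

If the data agree in the water and the air velocity is bounded in $L^2$, then $\mathcal D(0)=O(\delta)$. Air-water flows therefore converge to the water wave, with $\mathcal D=O(\delta+\nu)$. This holds although the inviscid two-fluid problem is subject to the Kelvin-Helmholtz instability.

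\section{Relative Energy Estimates}\label{s3}

Let $V$ be a test field, and let $\phi$ be such that $\phi-gz$ is a test function. We do not assume that $(V,\phi)$ solves any equation. Set
\begin{equation}\label{F}
D:=\partial_t+V\cdot\nabla,\qquad \bar\chi:=\mathbf 1_{\{\phi<0\}},\qquad F:=DV+g\boldsymbol e-\nabla\phi .
\end{equation}
Thus $F$ is the residual of the momentum equation for the pressure $-\phi$. Since $0\le\chi\le1$,
\begin{equation}\label{sign}
\chi\phi+\phi_-=(\chi-\bar\chi)\phi=|\chi-\bar\chi|\,|\phi|\ge\chi\phi_+ .
\end{equation}
The effective relative energy of a finite-energy solution is
\[
\E(t):=\int\Big(\frac12\rho|v-V|^2+|\chi-\bar\chi|\,|\phi|\Big)(t)+\frac12\tr\Rey(t)(\overline\Omega).
\]

\begin{lemma}\label{rel}
For a.e. $t\in[0,T]$,
\[
\E(t)+\int_0^t\!\!\int|S|^2\le\E(0)+\int_0^t\mathcal I(\tau)\dd\tau,
\]
where
\begin{align*}
\mathcal I:={}&-\int\rho\,(v-V)\otimes(v-V):\nabla V-\int_{\overline\Omega}\nabla V:\dd\Rey\\
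&-\int(v-V)\cdot(\chi F+\delta DV)+\int(\chi-\bar\chi)D\phi+\sqrt\nu\int S:\nabla V .
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{sign},
\begin{equation}\label{split}
\E=E+\int\rho\Big(\frac12|V|^2-v\cdot V\Big)+\int\chi(\phi-gz)+\int\phi_-,
\end{equation}
with $E(0)=E_0$. We compute the derivatives of the last three terms. Each identity below is meant after integration over $(0,t)$.

Use Definition \ref{def}(c) with $V$, and Definition \ref{def}(b) with $\frac12|V|^2$. Since $\partial_tV+v\cdot\nabla V=DV+(v-V)\cdot\nabla V$, we obtain
\begin{align*}
\frac{\rm d}{{\rm d}t}\int\rho\Big(\frac12|V|^2-v\cdot V\Big)
={}&-\int\rho(v-V)\cdot\big(DV+(v-V)\cdot\nabla V\big)+g\int\chi V\cdot\boldsymbol e\\
&+\sqrt\nu\int S:\nabla V-\int_{\overline\Omega}\nabla V:\dd\Rey .
\end{align*}
Definition \ref{def}(b) with $\psi=\phi-gz$ gives
\[
\frac{\rm d}{{\rm d}t}\int\chi(\phi-gz)=\int\chi\big(D\phi+(v-V)\cdot\nabla\phi-g\,v\cdot\boldsymbol e\big).
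\]
The function $\phi_-$ is Lipschitz and compactly supported in $[0,T]\times\overline\Omega$. As $V$ is divergence free and tangent to the bottom, $\int V\cdot\nabla\phi_-=0$. Hence
\[
\frac{\rm d}{{\rm d}t}\int\phi_-=\int D\phi_-=-\int\bar\chi D\phi .
\]
The three right-hand sides add up to $\mathcal I$. The lemma follows from \eqref{split} and Definition \ref{def}(a).
\end{proof}

The next lemma identifies the errors that $\E$ can absorb. The term $\phi_+$ in \eqref{hyp} allows $F$ to be nonzero outside the reference fluid.

\begin{lemma}\label{stab}
Suppose that, for some $K\ge1$ and $r\ge0$,
\begin{equation}\label{hyp}
|\nabla V|\le K,\qquad |D\phi|\le K|\phi|,\qquad |F|^2\le K(\phi_++r^2)
\end{equation}
on $[0,T]\times\Omega$, and that $\int(|DV|^2+|\nabla V|^2)\le K$ on $[0,T]$. Then
\[
\E(t)\le e^{(4K+1)t}\big(\E(0)+Kt\,(r^2M+\delta+\nu)\big)\qquad\text{for a.e. }t\in[0,T].
\]
\end{lemma}

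\begin{proof}
Since $\Rey$ is positive semidefinite, the first two terms of $\mathcal I$ are together at most $2K\E$. By Young's inequality and \eqref{sign}, the third is at most
\[
\frac12\int\big(\rho|v-V|^2+\chi|F|^2+\delta|DV|^2\big)\le\E+\frac K2\big(\E+r^2M+\delta\big).
\]
The fourth is at most $K\int|\chi-\bar\chi||\phi|\le K\E$, and the last is at most $\int|S|^2+\frac14K\nu$. Lemma \ref{rel} now gives
\[
\E(t)\le\E(0)+Kt\,(r^2M+\delta+\nu)+(4K+1)\int_0^t\E\dd\tau .
\]
By \eqref{split}, $\E\in L^\infty(0,T)$, so Gr\"onwall's inequality applies.
\end{proof}

\section{The Shallow-Water Limit with a Moving Shoreline}\label{s4}

In this section, constants depend on $b$, $T$, and the regular solution, but not on $\e,\delta,\nu$. We take $\e_0\le1$ so small that $\e_0\|H\|_{L^\infty}\le\frac12$, and decrease it once more below.

\subsection{Continuation to the Dry Region}

\begin{proof}[Proof of Lemma \ref{signed}]
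If there is no shoreline, take $H=h$. Otherwise, we proceed in two steps.

\smallskip
\noindent{\bf 1.} The distance to $\omega(0)$ is $C^2$ in an outer neighborhood of $\partial\omega(0)$. Hence there is $\zeta_0\in C^1(\T^d)$ that equals $\ell(0,\cdot)^2$ near $\overline{\omega(0)}$ and is positive outside $\overline{\omega(0)}$. Let $\zeta$ solve $D_U\zeta=0$ with $\zeta(0)=\zeta_0$. The flow of $U$ is uniformly bi-Lipschitz and maps $\omega(0)$ onto $\omega(t)$. Therefore $\zeta\in C^1$ and
\[
c\,\ell^2\le\zeta\le C\ell^2,\qquad|\nabla\zeta|\le C\ell .
\]

Let $x\notin\overline{\omega(t)}$, and let $x'\in\partial\omega(t)$ be a nearest point. Then $x-x'=\ell n$, where $n$ is the outer normal at $x'$. Since $\tilde h(t,x')=0$, Taylor's formula gives
\[
\tilde h(t,x)\le\ell\,\partial_n\tilde h(t,x')+C\ell^2.
\]
Moreover, $\partial_n\tilde h(t,x')=-|\nabla\tilde h(t,x')|$, because $\tilde h$ vanishes on the shoreline and is positive in $\omega(t)$. Put $H:=\tilde h-\Lambda\zeta$ with a large constant $\Lambda$. Then $H=h$ on $\overline{\omega(t)}$, and
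\[
H(t,x)\le-\ell^2-\ell\,|\nabla\tilde h(t,x')|\qquad\text{for }x\notin\overline{\omega(t)}.
\]
This gives $H_+=h$ and both lower bounds for $H_-$.

\smallskip
\noindent{\bf 2.} The functions
\[
\tilde R_1:=\partial_t\tilde h+\dv(\tilde hU),\qquad\tilde R_2:=D_UU+\nabla(\tilde h+b)
\]
are $C^2$ and vanish in $\omega(t)$. Their spatial gradients therefore vanish on $\overline{\omega(t)}$ as well, so that $|\tilde R_1|+|\tilde R_2|\le C\ell^2$. Since
\[
R_1=\tilde R_1-\Lambda\zeta\dv U,\qquad R_2=\tilde R_2-\Lambda\nabla\zeta,
\]
we obtain $|R_1|+|R_2|^2\le C\ell^2\le CH_-$.
\end{proof}

\subsection{The Non-Hydrostatic Pressure}

The hydrostatic choice $\phi=\sigma$ leaves a vertical residual of order $\e$. We remove it by taking
\begin{equation}\label{phi}
\phi:=k\sigma,\qquad k:=1+\theta'(s)\Big(\e^2a_0+\frac\e2(s+\e H)a_1\Big),
\end{equation}
with $a_0,a_1$ as in \eqref{a01}. These two functions are $C^1$, because $U\in C^3$. Since $|k-1|\le C\e$, we may decrease $\e_0$ so that
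\begin{equation}\label{k}
\tfrac12\le k\le2 .
\end{equation}
In particular, \eqref{Veps} and \eqref{F} define the same function $\bar\chi$. We have $\phi=gz-(b+H)+q$, where
\begin{equation}\label{q}
q:=(k-1)\sigma=\theta'(s)\Big(\e a_0(s-\e H)+\frac{a_1}2(s^2-\e^2H^2)\Big).
\end{equation}
Hence $\phi-gz$ is a test function.

\begin{lemma}\label{consist}
The field $V^\e$ is a test field. The pair $(V^\e,\phi)$ satisfies the hypotheses of Lemma \ref{stab} with $r=\e^2$ and with $K$ independent of $\e$. Moreover,
\begin{equation}\label{Fform}
F=(R_2-\nabla_xq,\ 0)\qquad\text{for }s\le1.
\end{equation}
\end{lemma}

\begin{proof}
We divide the proof into three steps.

\smallskip
\noindent{\bf 1.} Since $\nabla s=(-\e\nabla b,1)$, we compute
\[
\dv V^\e=\theta'\dv U-\e\theta''U\cdot\nabla b+\e\theta''U\cdot\nabla b-\theta'\dv U=0,
\qquad Ds=-\theta(s)\dv U .
\]
In particular, $V^\e$ is tangent to $\{s=0\}$. It is supported in $\{s\le2\}$ and is bounded in $C^2$ uniformly in $\e$. This gives the required bounds on $\nabla V^\e$ and $DV^\e$. We also have $|Dk|\le C$. By \eqref{k}, it remains to prove that
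\begin{equation}\label{goal}
|D\sigma|\le C|\sigma|,\qquad|F|^2\le C(\sigma_++\e^4).
\end{equation}
Note that
\begin{equation}\label{Fgen}
F=DV^\e+\big(\nabla(b+H),0\big)-\nabla q.
\end{equation}

\smallskip
\noindent{\bf 2.} Let $s\le1$. Here $D$ acts as $D_U$ on functions of $(t,x)$, and $Ds=-s\dv U$. Hence
\[
D\sigma=-\frac s\e\dv U-D_UH=-\sigma\dv U-R_1 .
\]
Since $s\ge0$, we have $H_-\le\sigma_+$. The first bound in \eqref{goal} thus follows from \eqref{res}.

Next, $V^\e=(U,\ \e U\cdot\nabla b-s\dv U)$, so that
\[
DV^\e=(D_UU,\ \e a_0+sa_1).
\]
By \eqref{q}, $\partial_zq=\e a_0+sa_1$. Together with \eqref{Fgen}, this proves \eqref{Fform}. Furthermore,
\begin{align*}
\nabla_xq={}&\e(s-\e H)\nabla a_0-\e^2a_0\nabla(b+H)\\
&+\tfrac12(s^2-\e^2H^2)\nabla a_1-a_1(\e s\nabla b+\e^2H\nabla H),
\end{align*}
whence $|\nabla_xq|\le C(\e+s)^2$. As $s=\e(\sigma+H)$ and $s\le1$, we have
\[
s\le\min\{\e\sigma_+,1\}+C\e,\qquad\text{and so}\qquad (\e+s)^4\le C(\e\sigma_++\e^4).
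\]
Finally, $|R_2|^2\le CH_-\le C\sigma_+$ by \eqref{res}. This proves the second bound in \eqref{goal}.

\smallskip
\noindent{\bf 3.} Let $s\ge1$. Then $\sigma\ge\frac1{2\e}$. On the other hand, $|D\sigma|\le C/\e$, and $|F|\le C$ by \eqref{q} and \eqref{Fgen}. Hence \eqref{goal} holds in this region too.
\end{proof}

\subsection{Coercivity and Convergence}

\begin{lemma}\label{coer}
At $t=0$ and for a.e. $t\in(0,T)$,
\begin{align}
&\int_{\T^d}\Big(\frac12|h^\e-h|^2+H_-h^\e\Big)\dd x\le\D,\label{c1}\\
&\frac1\e\int|\chi-\bar\chi|\le C\D^{1/2},\qquad\frac M\e\le C\big(1+\D^{1/2}\big),\label{c2}\\
&\frac1\e\int\chi|v-V^\e|+\frac1\e\int|\chi v-\bar\chi V^\e|\le C\big(\D^{1/2}+\D\big).\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Fix $x$ and use $Z=s/\e$ as the vertical variable. Since $0\le\chi\le1$ and $\int_0^\infty\chi\dd Z=h^\e$, we have $\int_0^\infty Z\chi\dd Z\ge\frac12(h^\e)^2$. Therefore
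\[
\int_0^\infty(\chi-\bar\chi)(Z-H)\dd Z\ge\frac12(h^\e)^2-Hh^\e+\frac12H_+^2=\frac12|h^\e-h|^2+H_-h^\e .
\]
The integrand on the left equals $|\chi-\bar\chi||\sigma|$. Integration in $x$ gives \eqref{c1}.

For $\lambda>0$, the set $\{|\sigma|\le\lambda\}$ has volume at most $2\e\lambda|\T^d|$. Hence
\[
\frac1\e\int|\chi-\bar\chi|\le2\lambda|\T^d|+\frac{\D}\lambda .
\]
Optimizing in $\lambda$ gives the first bound in \eqref{c2}. The second follows, since $\int\bar\chi\le C\e$.

By the Cauchy-Schwarz inequality, $\e^{-1}\int\chi|v-V^\e|\le(M/\e)^{1/2}(2\D)^{1/2}$. Combining this with \eqref{c2} and the boundedness of $V^\e$ gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $\E$ be the relative energy of the pair $(V^\e,\phi)$. By \eqref{k}, $\frac12\e\D\le\E\le2\e\D$. Lemmas \ref{stab} and \ref{consist} yield
\[
\D(t)\le C\Big(\D(0)+\e^4\,\frac M\e+\frac{\delta+\nu}\e\Big).
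\]
By \eqref{c2} at $t=0$, $M/\e\le C(1+\D(0))$. This proves \eqref{mainest}.

Under \eqref{prepared}, we obtain $\D(t)\le C\e^4$. The horizontal part of $V^\e$ equals $U$ where $\bar\chi=1$. Thus $m^\e-hU$ is the horizontal part of $\e^{-1}\int(\chi v-\bar\chi V^\e)\dd z$. The corollary now follows from Lemma \ref{coer} and the lower bounds for $H_-$ in Lemma \ref{signed}.
\end{proof}

\subsection{Optimality of the Rate}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose a smooth field $\Xi(t,x)$, compactly supported in $\{0<t<T,\ x\in\omega(t)\}$, such that
\[
I:=\int_0^T\!\!\int_{\T^d}\mathcal N\cdot\Xi\dd x\dd t\ne0.
\]
Let $W$ be the test field given by the formula for $V^\e$ with $U$ replaced by $\Xi$. Define
\begin{align*}
\mathcal L(\chi,v,\Rey):={}&\frac1\e\int_0^T\!\!\int\chi\big(v\cdot\partial_tW+v\otimes v:\nabla W-gW\cdot\boldsymbol e\big)\\
&+\frac1\e\int_0^T\!\!\int_{\overline\Omega}\nabla W:\dd\Rey .
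\end{align*}
By Definition \ref{def}(c), $\mathcal L(\chi,v,\Rey)=0$. Put $\mathcal D^*:=\operatorname{ess\,sup}_t\D(t)$. We may assume that $\mathcal D^*\le1$, since otherwise there is nothing to prove.

\smallskip
\noindent{\bf 1.} The field $W$ is bounded in $C^1$ uniformly in $\e$, and
\[
g|W\cdot\boldsymbol e|\le C(1+s/\e)\le C(1+|\sigma|).
\]
We also have
\[
|\chi v\otimes v-\bar\chi V^\e\otimes V^\e|\le C\big(\chi|v-V^\e|^2+\chi|v-V^\e|+|\chi-\bar\chi|\big).
\]
Hence \eqref{Deps}, \eqref{c2}, and \eqref{c3} imply
\begin{equation}\label{Ldiff}
|\mathcal L(\bar\chi,V^\e,0)|=|\mathcal L(\bar\chi,V^\e,0)-\mathcal L(\chi,v,\Rey)|\le C(\mathcal D^*)^{1/2}.
\end{equation}

\smallskip
\noindent{\bf 2.} Since $|D\phi|\le K|\phi|$, the sign of $\phi$ is constant along the flow of $V^\e$. Thus $\bar\chi$ is transported by this volume-preserving flow, and $\int_0^T\!\int\bar\chi\,D(V^\e\cdot W)=0$. Moreover, $\int\bar\chi\nabla\phi\cdot W=-\int\nabla\phi_-\cdot W=0$. Consequently,
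\[
\mathcal L(\bar\chi,V^\e,0)=-\frac1\e\int_0^T\!\!\int\bar\chi\,F\cdot W=\frac1\e\int_0^T\!\!\int\bar\chi\,\nabla_xq\cdot\Xi ,
\]
where we used \eqref{Fform} and the fact that $R_2=0$ in the wet region.

In that region, \eqref{q} gives $q=0$ at $s=\e h$, as well as
\[
\int_0^{\e h}q\dd s=-\e^3\Big(\frac{h^2}2a_0+\frac{h^3}3a_1\Big),\qquad q|_{s=0}=-\e^2\Big(ha_0+\frac{h^2}2a_1\Big).
\]
By the Leibniz rule,
\[
\int_{\e b}^{\e(b+h)}\nabla_xq\dd z=\nabla\int_0^{\e h}q\dd s+\e\,q|_{s=0}\nabla b=-\e^3\mathcal N .
\]
Therefore $\mathcal L(\bar\chi,V^\e,0)=-\e^2I$, and \eqref{Ldiff} gives $\mathcal D^*\ge c\,\e^4$.
\end{proof}

\section{Weak-Strong Uniqueness for Water Waves}\label{s5}

\begin{proof}[Proof of Theorem \ref{ws}]
We construct a pair $(V,\phi)$ to which Lemma \ref{stab} applies with $r=0$.

\smallskip
\noindent{\bf 1.} Extend the horizontal part of $\bar v$ to a compactly supported $C^3$ field $u$ on $[0,T]\times\overline\Omega$. Subtract from it $\int_\beta^\infty u\dd z$ times a bump function of $z$ that has unit integral and is supported above $\max\bar\eta$. We may thus assume that $\int_\beta^\infty u\dd z=0$. Put
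\[
V:=\Big(u,\ -\dv_x\int_{\beta(x)}^zu(t,x,z')\dd z'\Big).
\]
This field is $C^2$, compactly supported, divergence free, and tangent to the bottom. In the fluid, the vertical components of $V$ and $\bar v$ have the same $z$-derivative and the same bottom value. Hence $V=\bar v$ there.

\smallskip
\noindent{\bf 2.} Since $\bar p$ vanishes on the surface, we can write $\bar p=k(\bar\eta-z)$ in the fluid, where
\[
k(t,x,z):=-\int_0^1\partial_z\bar p\big(t,x,\bar\eta+\tau(z-\bar\eta)\big)\dd\tau .
\]
This function is $C^2$, and $k\ge c_0$ by \eqref{taylor}. Extend it to a $C^2$ function on $[0,T]\times\overline\Omega$ that is bounded below by a positive constant and equals $g$ for large $z$. Put $\phi:=k(z-\bar\eta)$. Then $\phi-gz$ is a test function, and $\E$ is comparable to $\mathcal D$.

\smallskip
\noindent{\bf 3.} The function $D\phi$ is Lipschitz in $z$, uniformly in $(t,x)$. It vanishes on the free surface, because the surface moves with $V$. Hence $|D\phi|\le C|z-\bar\eta|\le C|\phi|$.

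The residual $F$ is bounded and Lipschitz in $z$, and it vanishes in the fluid by \eqref{euler}. Hence
\[
|F|^2\le C\min\{1,(z-\bar\eta)_+^2\}\le C\phi_+ .
\]
The remaining hypotheses of Lemma \ref{stab} hold since $V$ is a fixed test field. That lemma gives the stated estimate. If $\delta=\nu=0$ and the data agree, then $\mathcal D$ vanishes for a.e. $t$, which is the uniqueness statement.
\end{proof}

\section{Existence of Finite-Energy Solutions}\label{s6}

\begin{proof}[Proof of Theorem \ref{exist}]
We use a Galerkin scheme with a light ambient fluid, and divide the proof into three steps.

\smallskip
\noindent{\bf 1.} By separability, there is a sequence of time-independent test fields with the following property: for each integer $R$, its members supported in $\{z\le R\}$ are $C^1$-dense among all time-independent test fields supported there. Let $\mathcal V_n$ be the span of the first $n$ members.

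We look for $v_n(t)\in\mathcal V_n$ with flow $X_n$. Set $\chi_n:=\chi_0\circ X_n^{-1}$ and $\rho_n:=\chi_n+\frac1n$. We require that, for all $V\in\mathcal V_n$,
\begin{gather}
\int\rho_n(\partial_tv_n+v_n\cdot\nabla v_n)\cdot V=-g\int\chi_nV\cdot\boldsymbol e,\label{gal}\\
\int\rho_n(0)\,v_n(0)\cdot V=\int\chi_0v_0\cdot V.\label{gal0}
\end{gather}

Extend a basis of $\mathcal V_n$ to compactly supported $C^2$ fields on $\T^d\times\R$. In \eqref{gal}, write every integral $\int\chi_nf$ as $\int\chi_0\,f\circ X_n$. Together with $\partial_tX_n=v_n\circ X_n$, this is an ordinary differential equation for
\[
(X_n-{\rm id},\,v_n)\in C_{\rm b}(\overline\Omega;\R^{d+1})\times\mathcal V_n.
\]
Its right-hand side is locally Lipschitz, because the mass matrix is bounded below by $\frac1n$ times the Gram matrix of the basis. Hence it has a local solution. The map $X_n(t)$ is a volume-preserving diffeomorphism of $\overline\Omega$, so \eqref{gal} holds and $0\le\chi_n\le1$.

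Taking $V=v_n(t)$ in \eqref{gal} shows that the energy is conserved. Taking $V=v_n(0)$ in \eqref{gal0} gives $\int\rho_n(0)|v_n(0)|^2\le\int\chi_0|v_0|^2$. Therefore
\begin{equation}\label{en}
\int\Big(\frac12\rho_n|v_n|^2+gz\chi_n\Big)(t)\le E_0,
\end{equation}
and the solution is global.

\smallskip
\noindent{\bf 2.} By \eqref{en}, we have $\|v_n/n\|_{L^2}\le Cn^{-1/2}$. Along a subsequence, we obtain the weak-$*$ limits
\[
\chi_n\rightharpoonup\chi\ \text{ in }L^\infty_{t,x,z},\qquad
\chi_nv_n\rightharpoonup m\ \text{ in }L^\infty_tL^2,\qquad
\rho_nv_n\otimes v_n\rightharpoonup\mathbb M,
\]
where $\mathbb M(t)$ is a bounded family of measures on $\overline\Omega$. The block matrices
\[
\begin{pmatrix}\rho_nv_n\otimes v_n&\chi_nv_n\\ \chi_nv_n^\top&\chi_n\end{pmatrix}
\]
are positive semidefinite, and so is their limit. It follows that $m=0$ a.e. on $\{\chi=0\}$. With $v:=m/\chi$ on $\{\chi>0\}$ and $v:=0$ elsewhere, it also follows that $\Rey:=\mathbb M-\chi v\otimes v$ is positive semidefinite. Definition \ref{def}(a) is a consequence of \eqref{en} and lower semicontinuity.

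\smallskip
\noindent{\bf 3.} The pair $(\chi_n,v_n)$ satisfies Definition \ref{def}(b). By \eqref{en},
\[
\int_{\{z>R\}}\chi_n\le\frac CR,\qquad\int_{\{z>R\}}\chi_n|v_n|\le\frac C{\sqrt R}.
\]
We may therefore pass to the limit for every test function.

Let $V$ be continuous and piecewise linear in time, with values in some $\mathcal V_N$. For $n\ge N$, \eqref{gal} and the transport of $\rho_n$ give
\[
\frac{\rm d}{{\rm d}t}\int\rho_nv_n\cdot V=\int\big(\rho_nv_n\cdot\partial_tV+\rho_nv_n\otimes v_n:\nabla V-g\chi_nV\cdot\boldsymbol e\big).
\]
Using \eqref{gal0} and letting $n\to\infty$, we obtain Definition \ref{def}(c) for this $V$. Every test field is a limit of such fields with a common compact support, with uniform convergence of $V$, $\partial_tV$, and $\nabla V$. To see this, interpolate linearly on a fine time grid, and then approximate the finitely many nodal values in $C^1$. Hence Definition \ref{def}(c) holds for all test fields.
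\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} B. Alvarez-Samaniego and D. Lannes, Large time existence for 3D water-waves and asymptotics, \emph{Invent. Math.} 171 (2008), 485--541.

\bibitem{BFH} D. Breit, E. Feireisl, and M. Hofmanov\'a, Solution semiflow to the isentropic Euler system, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 167--194.

\bibitem{Br} Y. Brenier, Remarks on the derivation of the hydrostatic Euler equations, \emph{Bull. Sci. Math.} 127 (2003), 585--595.

\bibitem{BDS} Y. Brenier, C. De Lellis, and L. Sz\'ekelyhidi Jr., Weak-strong uniqueness for measure-valued solutions, \emph{Comm. Math. Phys.} 305 (2011), 351--361.

\bibitem{BN} D. Bresch and P. Noble, Mathematical justification of a shallow water model, \emph{Methods Appl. Anal.} 14 (2007), 87--118.

\bibitem{CG} G. F. Carrier and H. P. Greenspan, Water waves of finite amplitude on a sloping beach, \emph{J. Fluid Mech.} 4 (1958), 97--109.

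\bibitem{CCCY} J. A. Carrillo, S. R. Charles, G.-Q. Chen, and D. Yuan, Nonlinear stability and instability of finite-energy solutions of the compressible Euler-Riesz equations with general pressure laws, arXiv:2607.26782 (2026).

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, and J. G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, \emph{Ann. of Math.} 178 (2013), 1061--1134.

\bibitem{CL} A. Castro and D. Lannes, Well-posedness and shallow-water stability for a new Hamiltonian formulation of the water waves equations with vorticity, \emph{Indiana Univ. Math. J.} 64 (2015), 1169--1270.

\bibitem{CY} G.-Q. Chen and D. Yuan, Relative entropy methods for rotating stars in the compressible Euler-Riesz equations, arXiv:2611.11059 (2026).

\bibitem{CCS} C.-H. A. Cheng, D. Coutand, and S. Shkoller, On the limit as the density ratio tends to zero for two perfect incompressible fluids separated by a surface of discontinuity, \emph{Comm. Partial Differential Equations} 35 (2010), 817--845.

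\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 515--616.

\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979), 167--179.

\bibitem{FH} J. Fischer and S. Hensel, Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020), 967--1087.

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, and M. A. Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625 (2023).

\bibitem{Ig} T. Iguchi, A shallow water approximation for water waves, \emph{J. Math. Kyoto Univ.} 49 (2009), 13--55.

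\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, \emph{Comm. Pure Appl. Math.} 68 (2015), 61--111.

\bibitem{KN} T. Kano and T. Nishida, Sur les ondes de surface de l'eau avec une justification math\'ematique des \'equations des ondes en eau peu profonde, \emph{J. Math. Kyoto Univ.} 19 (1979), 335--370.

\bibitem{La} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Amer. Math. Soc., Providence, 2013.

\bibitem{La2} D. Lannes, Modeling shallow water waves, \emph{Nonlinearity} 33 (2020), R1--R57.

\bibitem{LM} D. Lannes and G. M\'etivier, The shoreline problem for the one-dimensional shallow water and Green-Naghdi equations, \emph{J. \'Ec. polytech. Math.} 5 (2018), 455--518.

\bibitem{Li} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford Univ. Press, 1996.

\bibitem{MR} N. Masmoudi and F. Rousset, Uniform regularity and vanishing viscosity limit for the free surface Navier-Stokes equations, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 301--417.

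\bibitem{MW} M. Ming and C. Wang, Water-waves problem with surface tension in a corner domain II: the local well-posedness, \emph{Comm. Pure Appl. Math.} 74 (2021), 225--285.

\bibitem{Ov} L. V. Ovsjannikov, Cauchy problem in a scale of Banach spaces and its application to the shallow water theory justification, in: Lecture Notes in Math. 503, Springer, 1976, 426--437.

\bibitem{dP} T. de Poyferr\'e, A priori estimates for water waves with emerging bottom, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 763--812.

\bibitem{Pu} F. Pusateri, On the limit as the surface tension and density ratio tend to zero for the two-phase Euler equations, \emph{J. Hyperbolic Differ. Equ.} 8 (2011), 347--373.

\bibitem{Re} G. Rein, Non-linear stability of gaseous stars, \emph{Arch. Ration. Mech. Anal.} 168 (2003), 115--130.

\bibitem{Th} W. C. Thacker, Some exact solutions to the nonlinear shallow-water wave equations, \emph{J. Fluid Mech.} 107 (1981), 499--508.

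\bibitem{Wu} S. Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999), 445--495.

\end{thebibliography}
\end{document}
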